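\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hL}{\widehat L}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
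\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Pointwise asymptotics for the space-time correlations of the Toda lattice: a Poisson process approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Toda lattice on $\Z$ in thermal equilibrium, at any temperature and pressure. We prove that the space-time correlation of any two conserved fields or currents equals $t^{-1}F(n/t)+O(t^{-7/6+\eps})$, uniformly in the site $n$, where $F$ is the explicit profile predicted by Generalized Hydrodynamics. No average in space or in time is taken. Convergence to $F$ was known only in the sense of distributions, and only at small pressure. As an application, we find the exact $1/t$ tails of the stretch and energy autocorrelations, and we show that the velocity autocorrelation of a tagged particle is integrable.
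\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we determine the long-time behaviour of the space-time correlation functions of the Toda lattice in thermal equilibrium. We show that at each single site they follow the ballistic law predicted by Generalized Hydrodynamics (GHD), with an error that is smaller by a power of time. The proof rests on the link between the Toda lattice and the $\beta$-ensemble at high temperature, which allows us to trade the lattice for a Poisson point process that moves freely.

We first introduce the model and the functions that enter the prediction.

\subsection{The Toda chain in thermal equilibrium}

The Toda chain has Hamiltonian $\sum_{j\in\Z}(\frac12p_j^2+e^{-r_j})$, where $r_j=q_{j+1}-q_j$. In the Flaschka variables \cite{Fla} $a_j=p_j$, $b_j=e^{-r_j/2}$, its equations of motion are
\begin{equation}\label{toda}
\dot a_j=b_{j-1}^2-b_j^2,\qquad \dot b_j=\tfrac12b_j(a_j-a_{j+1}).
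\end{equation}
The Lax matrix $L$ is the Jacobi matrix with $L_{j,j}=a_j$ and $L_{j,j+1}=L_{j+1,j}=b_j$. The \emph{conserved fields} and their \emph{currents} are
\[
Q^{[0]}_j=r_j,\quad J^{[0]}_j=-a_j,\qquad Q^{[k]}_j=(L^k)_{j,j},\quad J^{[k]}_j=b_{j-1}(L^k)_{j,j-1}\quad(k\ge1),
\]
and they satisfy $\dot Q^{[k]}_j=J^{[k]}_j-J^{[k]}_{j+1}$.

Fix a pressure parameter $\alpha>0$. In \emph{thermal equilibrium} all the entries are independent, $a_j$ is a standard Gaussian, and $b_j^2$ has density $x^{\alpha-1}e^{-x}/\Gamma(\alpha)$. This is the Generalized Gibbs Ensemble with potential $x^2/2$. Other temperatures reduce to this one through the symmetry $(a,b)(t)\mapsto(ca,cb)(ct)$. The flow \eqref{toda} is almost surely well defined and preserves this measure, see \cite[Propositions 2.5 and 4.7]{Agg1}. For a local observable $u$ we write $u_n(t)$ for its translate to site $n$ and time $t$, and we set
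\[
S_{u,u'}(n,t)=\Cov\big(u_n(t),u'_0(0)\big).
\]

Let $\rho/\alpha$ be the limiting eigenvalue density of the Gaussian $\beta$-ensemble of size $N$ with $\beta=2\alpha/N$. It is known \cite{Opp,ABG,DS,Sp1} that
\begin{equation}\label{rho}
\rho(\lambda)=\frac{\Gamma(\alpha)}{\sqrt{2\pi}}\,e^{-\lambda^2/2}\,\Big|\int_0^\infty x^{\alpha-1}e^{-x^2/2+i\lambda x}\di x\Big|^{-2},
\end{equation}
and that $\rho$ solves the thermodynamic Bethe ansatz equation
\begin{equation}\label{tba}
\log\rho=-\frac{\lambda^2}2+\cV\rho+\mathrm{const},\qquad \int\rho=\alpha,\qquad\text{where}\quad \cV g(\lambda)=2\int\log|\lambda-x|\,g(x)\di x.
\end{equation}
We define
\[
\gamma=\partial_\alpha\log\rho,\qquad f_1=-\partial_\lambda\log\rho,\qquad v=f_1/\gamma.
\]
The function $v$ is the \emph{effective velocity}, in lattice sites per unit of time. We denote by $\cP$ the space of smooth functions on $\R$ which, together with all their derivatives, grow at most polynomially. Note that $\cV g\in\cP$ for every Schwartz function $g$.

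\begin{lemma}\label{lem:rho}
Let $\alpha>0$. There exist $c,C>0$ such that the following holds.
\begin{enumerate}
\item[(a)] $\rho\le Ce^{-\lambda^2/4}$ and $c\le\gamma\le C\log(2+|\lambda|)$. Moreover $\gamma,f_1\in\cP$.
\item[(b)] For each $k\ge0$ there is a unique continuous function $f_k$ of polynomial growth with
\begin{equation}\label{dress}
f_k-\cV(\rho f_k)=\lambda^k+\mathrm{const},\qquad \int\rho f_k=-\delta_{k,0}.
\end{equation}
It belongs to $\cP$. One has $f_0=-\gamma$, $f_1$ is the function above, and $f_2=\lambda f_1-1$.
\item[(c)] $v$ is an odd increasing bijection of $\R$, with $v'\ge c\gamma^{-2}$ and $c|\lambda|\le\gamma|v|\le|\lambda|$.
\end{enumerate}
\end{lemma}

We prove this lemma in Appendix \ref{app:rho}.

\subsection{Main results of the paper}

To the fields and currents we attach the \emph{dressed} functions $(Q^{[k]})^\dr=f_k$ and $(J^{[k]})^\dr=vf_k$. For two such observables $u,u'$, we define a profile $F_{u,u'}$ on $\R$ by
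\begin{equation}\label{profile}
F_{u,u'}\big(v(\lambda)\big)=\frac{\rho(\lambda)\gamma(\lambda)}{v'(\lambda)}\,u^\dr(\lambda)\,u'^{\,\dr}(\lambda).
\end{equation}
By Lemma \ref{lem:rho}, it is a Lipschitz function with Gaussian decay. Doyon \cite{Doy} and Spohn \cite{Sp2} predicted from GHD that $S_{u,u'}(n,t)\simeq t^{-1}F_{u,u'}(n/t)$. This is the Landau--Lifshitz theory of the Toda lattice. It was compared site by site with molecular dynamics in \cite{MGK}, with an agreement of a few percent. In the notation of \cite{MGK}, $\rho=\rho_{\mathsf n}$, $\gamma=\nu\varsigma_0^\dr$ and $v=v^{\rm eff}/\nu$.

The static input of this prediction is well understood. Spohn \cite{Sp1} related the Lax matrix to the high-temperature $\beta$-ensemble, and large deviation principles were proved in \cite{GM,GGKL}. Mazzuca and Memin \cite{MM} proved a Central Limit Theorem for the conserved fields and computed the susceptibility matrix $\sum_nS_{u,u'}(n,0)$, with the computation of $S_{u,u'}(n,t)$ as their motivation.

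Results on the dynamics are more recent. Aggarwal \cite{Agg1,Agg2} defined quasiparticles through the localized eigenvectors of $L$, and proved that they move at the effective velocity when $\alpha$ is small. Aggarwal and Nicoletti obtained their Gaussian fluctuations \cite{AN1}, and a hydrodynamic limit at low density \cite{AN2}. The closest result to ours is in \cite{AN1}: for $\alpha$ small enough, $x\mapsto tS_{u,u'}(\lfloor xt\rfloor,t)$ converges to $F_{u,u'}$ \emph{as a distribution}, for the conserved fields. Such a statement involves a sum over order $t$ sites, so it gives no information on the correlation at a given site. Pointwise asymptotics are available for hard rods, where the correlations can be computed exactly \cite{LPS}.

\paragraph{Statement of the results.} Our main theorem proves the prediction at every site and for every pressure.

\begin{theorem}\label{thm:main}
Let $\alpha>0$, and let $u,u'$ be any two of the observables $Q^{[k]},J^{[k]}$, $k\ge0$. For every $\eps>0$ there exists $C$ such that, for all $t\ge1$ and all $n\in\Z$,
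\[
\Big|S_{u,u'}(n,t)-\frac1tF_{u,u'}\Big(\frac nt\Big)\Big|\le C\,t^{-7/6+\eps}.
\]
\end{theorem}

A key step is the following result. It says that the correlations of \emph{all} polynomial local observables are smooth on the diffusive scale. We write $\nabla g(n)=g(n)-g(n-1)$.

\begin{theorem}\label{thm:smooth}
Let $\alpha>0$, and let $u,u'$ be polynomials in finitely many of the variables $a_j,b_j,r_j$. For every $m\ge1$ and $\eps>0$ there exists $C$ such that, for $t\ge2$ and $|n|\le2t\log^2t$,
\[
|\nabla^mS_{u,u'}(n,t)|+|\partial_t^mS_{u,u'}(n,t)|\le C\,t^{-m/2+\eps}.
\]
\end{theorem}

\begin{remark}
The proof has three ingredients.
\begin{itemize}
\item The spectral measure of the half-line Lax matrix is a Dirichlet process. This follows from the Dumitriu--Edelman model \cite{DE}, and it is a theorem of Nakano, Trinh and Trinh \cite{NTT}. After normalization, the eigenvalues and the logarithms of their weights form a Poisson process. By Moser's solution \cite{Mos}, its points move at constant speed.
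\item We add a point whose trajectory separates the two observables, and we displace the other points to cancel its scattering shift. The net effect is to translate one observable by one site, and the law changes by only about $t^{-1/2}$. This proves Theorem \ref{thm:smooth}, and allows us to average the observables on a scale just below $\sqrt t$.
\item Up to a small error, an averaged field or current is a compensated Poisson integral. The covariance of two such integrals is given by an exact formula, whose leading term is \eqref{profile}.
\end{itemize}
\end{remark}

\begin{remark}
Several tools are borrowed. Adding one eigenvalue is the double commutation method \cite{GT}. Identity \eqref{thouless} is a form of the Thouless formula, and the same mechanism underlies the asymptotic scattering relation of \cite{Agg1}, where localization was first used for these dynamics. Extracting independent smoothing variables is in the spirit of the Bernoulli part method for local limit theorems \cite{McD}. We do not use the asymptotic results of \cite{Agg1,Agg2,AN1,AN2}.
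\end{remark}

\textbf{The text is arranged as follows.} In Section \ref{sec:appl} we apply Theorem \ref{thm:main} to the physical fields. In Section \ref{sec:poisson} we set up the Poisson representation and state its properties. We prove Theorem \ref{thm:smooth} in Section \ref{sec:smooth}, and Theorem \ref{thm:main} in Section \ref{sec:main}. Section \ref{sec:tech} contains the proofs deferred from Section \ref{sec:poisson}, and Section \ref{sec:concl} lists open questions. Two auxiliary lemmas are proved in Appendices \ref{app:rho}--\ref{app:green}.

\section{Application}\label{sec:appl}

\subsection{Stretch, momentum and energy}

The fields simulated in \cite{MGK} are the stretch $r_j$, the momentum $p_j$ and the energy
\[
e_j=\tfrac12p_j^2+e^{-r_j}=\tfrac12\big(Q^{[2]}_j+J^{[1]}_{j+1}-J^{[1]}_j\big).
\]
Since the profiles are Lipschitz, the two currents cancel at leading order, and we deduce the following.

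\begin{corollary}\label{cor:phys}
The estimate of Theorem \ref{thm:main} holds for $u,u'\in\{r,p,e\}$, with
\[
r^\dr=-\gamma,\qquad p^\dr=f_1,\qquad e^\dr=\tfrac12(\lambda f_1-1).
\]
Moreover, $\sum_{n\in\Z}|S_{u,u'}(n,t)-t^{-1}F_{u,u'}(n/t)|=O(t^{-1/6+\eps})$.
\end{corollary}

The last bound follows by summing over $|n|\le t\log^2t$ and using \eqref{outside} for the other sites.

\subsection{Autocorrelations and the tagged particle}

The site $n=0$ corresponds to $\lambda=0$. There, \eqref{rho} and \eqref{ermakov} give
\[
\rho(0)=\frac{\sqrt2\,\Gamma(\frac{\alpha+1}2)}{\pi\,\Gamma(\frac\alpha2)},\qquad \gamma(0)=\partial_\alpha\log\rho(0),\qquad f_1(0)=0,\qquad f_1'(0)=2\pi^2\rho(0)^2+1-2\alpha>0.
\]

\begin{corollary}[Long-time tails]
For every $\alpha>0$,
\[
\lim_{t\to\infty}t\,\Cov\big(r_0(t),r_0(0)\big)=\frac{\rho(0)\gamma(0)^4}{f_1'(0)},\qquad
\lim_{t\to\infty}t\,\Cov\big(e_0(t),e_0(0)\big)=\frac{\rho(0)\gamma(0)^2}{4f_1'(0)},
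\]
while $\Cov(p_0(t),p_0(0))=O(t^{-7/6+\eps})$. In particular, the Green--Kubo integral for the self-diffusion constant $D=\int_0^\infty\Cov(p_0(t),p_0(0))\di t$ converges absolutely, and
\[
\Var\big(q_0(t)-q_0(0)\big)=2Dt+O(t^{5/6+\eps}).
\]
\end{corollary}

\section{Poisson Representation Method}\label{sec:poisson}

From now on $t$ is large, and
\[
\Theta=\log^2t,\qquad R=\log^3t,\qquad N=\lceil t\log^5t\rceil.
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(t^{-D})$ for every $D$. A random variable is \emph{negligible} if its $L^p$ norm is $O(t^{-D})$ for all $p<\infty$ and all $D$. We write $X\approx X'$ if $X-X'$ is negligible. We write $X\prec\zeta$ if $\|X\|_p=O(t^\beta\zeta)$ for all $p<\infty$ and all $\beta>0$. All these bounds are uniform in the sites, times and spectral parameters involved.

\subsection{The model}

Let $\Pi$ be the Poisson process of points $x=(\lambda,y)\in[-R,R]\times[-N^2,\infty)$ with intensity
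\[
\Lambda(\di x)=\rho(\lambda)\varpi(y)\,\di\lambda\,\di y,\qquad \varpi(y)=1\ \text{ for }y\le-t,\qquad\varpi(y)=e^{-e^y}\ \text{ for }y>-t.
\]
Its total mass is $O(N^2)$. We define the measures
\[
\mu=\sum_{(\lambda,y)\in\Pi}e^y\delta_\lambda+e^{-N^2}\sum_{i=1}^{4N}\delta_{i/4N},\qquad \mu_s(\di\lambda)=e^{-s\lambda}\mu(\di\lambda).
\]
We call the $4N$ deterministic atoms \emph{anchors}; they only serve to exclude degenerate configurations. Let $\hL(s)$ be the finite Jacobi matrix with spectral measure proportional to $\mu_s$. We denote its entries by $\hat a_j(s)$ and $\hat b_j(s)=e^{-\hat r_j(s)/2}$, and its top left $j\times j$ block by $\hL_j$. Then $\|\hL(s)\|\le R$, and the entries solve \eqref{toda} with open boundary conditions \cite{Mos}.

\begin{proposition}\label{prop:couple}
One can couple $\Pi$ with the stationary Toda lattice so that, w.o.p.,
\[
|\hat a_j(s)-a_j(s)|+|\hat r_j(s)-r_j(s)|\le e^{-N}
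\]
for $s=0$ and $1\le j\le2N$, and also for $|s|\le2t$ and $N/2\le j\le2N$.
\end{proposition}

We use three standard facts on Poisson processes \cite[Chapters 4 and 18]{LP}. The first is the Mecke formula $\E\sum_{x\in\Pi}G(x,\Pi-\delta_x)=\int\E\,G(x,\Pi)\Lambda(\di x)$. The other two follow from it. Set
\[
D_xG=G(\Pi+\delta_x)-G(\Pi),\qquad \cI(\zeta)=\sum_{x\in\Pi}\zeta(x,\Pi-\delta_x)-\int\zeta(x,\Pi)\Lambda(\di x).
\]
Then, when all the terms are square integrable,
\begin{align}
\E[G\,\cI(\zeta)]&=\E\int\zeta(x)\,D_xG\,\Lambda(\di x),\label{dual}\\
\E[\cI(\zeta)\cI(\zeta')]&=\E\int\zeta\zeta'\,\di\Lambda+\E\iint D_{x'}\zeta(x)\,D_x\zeta'(x')\,\Lambda(\di x)\Lambda(\di x').\label{iso}
\end{align}

\subsection{Adding an atom}

Let $\sigma$ be a measure on $[-R,R]$ with finite support. We denote by $\tau_j(\sigma)$ its $j\times j$ Hankel determinant, and by $p_0,p_1,\dots$ its orthonormal polynomials. Its Jacobi coefficients are given by
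\begin{equation}\label{tau}
q_j=-\log(\tau_j/\tau_{j-1}),\qquad r_j=q_{j+1}-q_j,\qquad a_j=\partial_sq_j(e^{-s\lambda}\sigma)\big|_{s=0}.
\end{equation}
Put $\mathbf p(\lambda)=(p_0(\lambda),\dots,p_{j-1}(\lambda))$ and
\begin{equation}\label{max}
K_j(\lambda;\sigma)=\|\mathbf p(\lambda)\|^2=\max_{\deg P<j}\frac{P(\lambda)^2}{\int P^2\di\sigma}.
\end{equation}
Let $c_j(\lambda,\lambda')$ be the cosine of the angle between $\mathbf p(\lambda)$ and $\mathbf p(\lambda')$. The rank-one formulas for determinants and inverses, and Heine's formula for $\tau_j$, give
\begin{align}
\tau_j(\sigma+w\delta_\lambda)&=\tau_j(\sigma)\big(1+wK_j(\lambda;\sigma)\big)=\tau_j(\sigma)+w\,\tau_{j-1}\big((\,\cdot-\lambda)^2\sigma\big),\label{add1}\\
K_j(\lambda;\sigma+w\delta_{\lambda'})&=K_j(\lambda;\sigma)\Big(1-\frac{wK_j(\lambda';\sigma)}{1+wK_j(\lambda';\sigma)}\,c_j(\lambda,\lambda')^2\Big).\label{add2}
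\end{align}

The central objects of the paper are
\[
Y_j(\lambda,s)=-s\lambda+\log K_j(\lambda;\mu_s),\qquad \pi_j(x,s)=\varsigma\big(y+Y_j(\lambda,s)\big),\qquad\varsigma(z)=\frac{e^z}{1+e^z},
\]
where $x=(\lambda,y)$. If $x$ is added to $\Pi$, then $\pi_j(x,s)$ is the squared norm of the new eigenvector on the sites $1,\dots,j$. Indeed, by \eqref{add2},
\begin{equation}\label{height}
H^f_j(s):=\sum_{i\le j}f(\hL(s))_{i,i}=\int f(\lambda)K_j(\lambda;\mu_s)\,\mu_s(\di\lambda)=\sum_{x\in\Pi}f(\lambda)\,\pi_j(x,s;\Pi-\delta_x)+\text{anchors}.
\end{equation}
Formula \eqref{add2} also reads
\begin{equation}\label{DY}
D_{x'}Y_j(\lambda,s)=\log\big(1-\pi_j(x',s)\,c_j(\lambda,\lambda')^2\big).
\end{equation}
We denote the increments of $Y$ by
\begin{equation}\label{incr}
\ell_j=Y_{j+1}-Y_j,\qquad \kappa_j=\partial_sY_j=\frac{\mathbf p\cdot\hL_j\mathbf p}{\|\mathbf p\|^2}-\lambda,\qquad\text{so that}\quad|\kappa_j|\le2R.
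\end{equation}

By \eqref{max} and Lagrange interpolation at the anchors, $|Y_j|$ and $|\hat q_j|$ are at most $CN^2+|\log\mu(\R)|$ for $j\le3N$ and $|s|\le2t$, whatever the configuration. Hence the quantities that we integrate have moments of polynomial growth in $t$. Restricting to an event that holds w.o.p.\ therefore has a negligible cost, and we do so without further comment.

\begin{lemma}\label{lem:far}
Let $|\lambda|\le R$ and $w,z>0$.
\begin{enumerate}
\item[(a)] If $wK_i(\lambda;\sigma)\le e^{-z}$ for $|i-j|\le1$, then $(a_j,r_j)(\sigma+w\delta_\lambda)=(a_j,r_j)(\sigma)+O(Re^{-z})$.
\item[(b)] If $wK_i(\lambda;\sigma)\ge e^{z}$ for $|i-j|\le1$, then
\[
(a_j,r_j)(\sigma+w\delta_\lambda)=(a_{j-1},r_{j-1})\big((\,\cdot-\lambda)^2\sigma\big)+O(Re^{-z}).
\]
\item[(c)] If $\sigma'=e^\theta\sigma+\sum_{i\le k}w_i\delta_{\nu_i}$ with $|\theta|\le\vartheta$, then
\[
e^{-\vartheta}K_{j-k}(\lambda;\sigma)\prod_{i\le k}\Big(\frac{\lambda-\nu_i}{2R}\Big)^2\le K_j(\lambda;\sigma')\le e^\vartheta K_j(\lambda;\sigma).
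\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), insert \eqref{add1} in \eqref{tau}. The errors come from $\log(1+(wK_i)^{\pm1})$ and from its $s$-derivative, which is bounded using \eqref{incr}. For (c) use \eqref{max}, restricted for the lower bound to polynomials that vanish at the $\nu_i$.
\end{proof}

Note that in (a) and (b) the main term does not depend on $w$.

\subsection{Tame observables}

\begin{definition}
Consider random variables $G_j(s)$, defined for $3N/4\le j\le3N/2$, $|s|\le2t$, and for $\sqrt t\le j\le3N/2$, $s=0$. We call them \textbf{tame} if, for every $\beta\in(0,1/4]$ and all large $t$, there is a function $\widetilde G$, bounded by $t^\beta$ and with Lipschitz constant at most $e^{t^\beta}$, such that
\[
G_j(s)\approx\widetilde G\big((a_{j+i}(s),r_{j+i}(s))_{|i|\le t^\beta}\big).
\]
\end{definition}

By Proposition \ref{prop:couple}, we may equally evaluate $\widetilde G$ on the hatted variables. At a fixed time, the translates of $\widetilde G$ split into $O(t^\beta)$ families of independent bounded variables. Thus Hoeffding's inequality gives, for deterministic coefficients $\omega_j$ and $\overline G=\E\widetilde G$,
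\begin{equation}\label{conc}
\sum_j\omega_j\big(G_j(s)-\overline G\big)\prec\Big(\sum_j\omega_j^2\Big)^{1/2}.
\end{equation}

We say that $X=(j,s)$ is a \emph{bulk point} if $|j-N|\le N/4$ and $|s|\le2t$. We then set
\[
Y_X(\lambda)=Y_j(\lambda,s),\qquad y_X(\lambda)=-j\gamma(\lambda)+sf_1(\lambda),\qquad Z_X(\lambda)=Y_X(\lambda)+y_X(\lambda).
\]
Finally, let $H^{[0]}_j=\hat q_{j+1}$, and $H^{[k]}_j=H^{\lambda^k}_j$ for $k\ge1$. For the matrix $\hL$ we have
\begin{equation}\label{heights}
H^{[k]}_j-H^{[k]}_{j-1}=Q^{[k]}_j,\qquad\partial_sH^{[k]}_j=-J^{[k]}_{j+1}.
\end{equation}

\begin{proposition}\label{prop:Y}
Let $|\lambda|,|\lambda'|\le R$, and let $X=(j,s)$, $X'=(j',s')$ be bulk points.
\begin{enumerate}
\item[(i)] $\log(1-c_j(\lambda,\lambda')^2)\prec1+|\log|\lambda-\lambda'||$. If $|\lambda-\lambda'|\ge1/t$, this quantity is tame.
\item[(ii)] For each $k\ge0$ there are constants $C_k,C_k'$ and a tame $U$ such that
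\[
H^{f_k}_j(s)-\int_{-R}^R\rho f_k\,Y_j(\lambda,s)\,\di\lambda=H^{[k]}_j(s)+C_kj+C_k's+U_j(s).
\]
\item[(iii)] $Z_X(\lambda)\prec\sqrt t$, and $(Z_X-Z_{X'})(\lambda)\prec(1+|j-j'|+|s-s'|)^{1/2}$.
\item[(iv)] $\|(Z_X-Z_{X'})(\lambda)-(Z_X-Z_{X'})(\lambda')\|_2\prec\sqrt t\,(|\lambda-\lambda'|+1/t)^{1/3}$.
\end{enumerate}
\end{proposition}

We postpone the proofs of Propositions \ref{prop:couple} and \ref{prop:Y} to Section \ref{sec:tech}.

\subsection{The geometry of two points}\label{sec:geom}

Fix $\eps\in(0,1/100)$ and let $|n|\le2t\Theta$. We place the two observables at
\[
A=(N,0),\qquad B=(N+n,t).
\]
Let $\lambda^*=v^{-1}(n/t)$, so that $|\lambda^*|\le R/2$ by Lemma \ref{lem:rho}. We set
\[
\eta=t^{-1/2+\eps},\qquad I=[\lambda^*-\eta,\lambda^*+\eta],\qquad I^c=[-R,R]\setminus I,\qquad\Delta=t^{1/2+\eps/2}.
\]
The curves $y_A$ and $y_B$ take values in $[-N^{3/2},-cN]$, and they differ by
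\[
d(\lambda)=y_A(\lambda)-y_B(\lambda)=t\gamma(\lambda)\big(v(\lambda^*)-v(\lambda)\big)=o(N).
\]
By Lemma \ref{lem:rho}(c), $d$ is positive for $\lambda<\lambda^*$ and negative for $\lambda>\lambda^*$, and
\begin{equation}\label{gap}
|d|\ge100\Delta\ \text{ on }I^c,\qquad\int_{I^c}\frac{\di\lambda}{|d(\lambda)|}\prec\frac1t.
\end{equation}

Let $X\in\{A,B\}$, with coordinates $(j_X,s_X)$. We say that $x=(\lambda,y)$ is \emph{left of $X$} if $y\ge y_X(\lambda)+\Delta$, \emph{right of $X$} if $y\le y_X(\lambda)-\Delta$, and \emph{near $X$} otherwise. By Proposition \ref{prop:Y}(iii) and \eqref{incr}, if $x$ is left ($+$) or right ($-$) of $X$, then w.o.p.
\begin{equation}\label{far}
\pm\big(y+Y_j(\lambda,s)\big)\ge\Delta/2\qquad\text{for all }|j-j_X|\le\sqrt t,\ |s-s_X|\le\sqrt t.
\end{equation}
By the Mecke formula, w.o.p.\ \eqref{far} holds simultaneously for all such points of $\Pi$, with $Y$ computed after removing the point in question. It also holds for the anchors, with the sign $-$, because $e^{-N^2+Y_j}$ is w.o.p.\ smaller than $e^{-N}$ at each of them.

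In physical terms, only the quasiparticles with $\lambda\in I$ can be near both $A$ and $B$.

\section{Smoothness of the correlation functions}\label{sec:smooth}

In this section we prove Theorem \ref{thm:smooth}. Since $\eps$ is arbitrary, it suffices to bound the two quantities by $O_\prec(\eta^m)$. We write $u_j(\sigma)$ for the observable $u$ at site $j$, evaluated on the Jacobi coefficients of a measure $\sigma$. We need the following estimate.

\begin{lemma}\label{lem:analytic}
Let $\theta_1,\dots,\theta_k$ be real functions on $[-R,R]$ bounded by $C\eta$, and let $(\cT_iG)(\sigma)=G(e^{-\theta_i}\sigma)$. Then
\[
\Big|\Big(\prod_{i\le k}(\cT_i-1)\,u_{N+n}\Big)(\mu_t)\Big|\le\Omega\prod_{i\le k}\|\theta_i\|_\infty,
\]
where $\Omega\prec1$ does not depend on the $\theta_i$.
\end{lemma}

\begin{proof}
Let $\theta$ be complex with $|\theta|\le1/4$, and let $E_j$ be the top left $j\times j$ block of $e^{\theta(\hL(t))}$. Then $\tau_j(e^\theta\mu_t)=\tau_j(\mu_t)\det E_j$, so that
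\[
q_j(e^\theta\mu_t)-q_j(\mu_t)=\log(E_j^{-1})_{j,j}.
\]
Since $\|E_j-1\|<0.3$, the right-hand side is analytic in $\theta$ and bounded by an absolute constant. By \eqref{tau} and Cauchy's estimate, $a_j(e^\theta\mu_t)$ is analytic and $O(R)$ for $|\theta|\le1/8$. Hence $u_{N+n}(e^\theta\mu_t)$ is analytic on this ball, and its supremum is $\prec1$. We write the mixed difference as an integral of a mixed derivative, and apply Cauchy's estimate again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The reflection $(a_j,r_j)\mapsto(-a_{-j},r_{-j-1})$ preserves the dynamics, the measure and the class of observables. So we may assume that $n\ge0$, that is $\lambda^*\ge0$. By Proposition \ref{prop:couple}, for $0\le k\le m$,
\begin{equation}\label{Sk}
S_{u,u'}(n-k,t)+\E[u]\,\E[u']\approx\E\big[u_{N+n-k}(\mu_t)\,u'_N(\mu)\big].
\end{equation}

\textbf{Step 1: a modification of $\Pi$.} For $\lambda\in I^c$ we use the coordinate $z=(y-y_B(\lambda))/|d(\lambda)|$. The curve $y_A$ is at $z=1$ if $\lambda<\lambda^*$, and at $z=-1$ if $\lambda>\lambda^*$. On $|z|\le1$ we have $\varpi=1$.

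Fix smooth functions $\chi_1,\dots,\chi_m:\R\to[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$, whose derivatives have disjoint supports. Fix also disjoint intervals $V_1,\dots,V_m\subset[\frac35,\frac45]$, and define the boxes
\[
\cB_i=\{-2\le\lambda\le-1,\ z\in V_i\}.
\]
Then $\Lambda(\cB_i)\ge ct$, and the points of $\cB_i$ are left of $B$ and right of $A$. For $\nu\in[-2,-1]$, let
\[
\theta_\nu(\lambda)=2\log\frac{\max(|\lambda-\nu|,e^{-\Theta})}{\lambda^*-\nu},\qquad(\cT_\nu G)(\sigma)=G\big(e^{-\theta_\nu\one_I}\sigma\big).
\]
We have $|\theta_\nu|\le3\Theta$. Since $\theta_\nu(\lambda^*)=0$, we also have $|\theta_\nu|\le C\eta$ on $I$.

Let $\mathsf S\subset\{1,\dots,m\}$. For $i\in\mathsf S$, sample $x_i=(\nu_i,y_i)$ from the normalized restriction of $\Lambda$ to $\cB_i$, independently of each other and of $\Pi$. Define
\[
\Psi(\lambda,y)=\Big(\lambda,\ y+\one_{I^c}(\lambda)\sum_{i\in\mathsf S}\theta_{\nu_i}(\lambda)\chi_i(z)\Big),\qquad\Pi'=\Psi^{-1}\Pi+\sum_{i\in\mathsf S}\delta_{x_i}.
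\]
By \eqref{gap}, $\Psi$ is increasing in $y$. Let $\mu'$ be the measure built from $\Pi'$.

\textbf{Step 2: the modification is a translation by $|\mathsf S|$ sites.} We claim that
\begin{equation}\label{transl}
u'_N(\mu')\approx u'_N(\mu),\qquad\Big(\prod_{i\in\mathsf S}\cT_{\nu_i}u_{N+n}\Big)(\mu'_t)\approx u_{N+n-|\mathsf S|}(\mu_t).
\end{equation}
W.o.p.\ the $\nu_i$ are at distance at least $e^{-\Theta}$ from each other and from all the atoms of $\mu$. Every measure that appears in this step is obtained from $\mu$ or $\mu_t$ by multiplying the weights by $e^{O(\Theta)}$ and adding some of the atoms $\nu_i$. By Lemma \ref{lem:far}(c), the bounds \eqref{far} hold for these measures, with $\Delta/4$ in place of $\Delta/2$, at bounded distance from $j_X$. So Lemma \ref{lem:far}(a),(b) can be applied to one atom at a time. Each application makes an error $O(Re^{-\Delta/4})$, and there are $O(N^2)$ atoms.

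The points moved by $\Psi^{-1}$ have $|z|\le1/2$, so they are not near $A$, and the points $x_i$ are right of $A$. This gives the first relation.

For the second one, we remove the atoms $\nu_i$ by Lemma \ref{lem:far}(b). This lowers the site by $|\mathsf S|$, and multiplies the remaining weights by $\prod_i(\lambda-\nu_i)^2$, which is a constant times $e^{\sum_i\theta_{\nu_i}}$. For $\lambda\in I$, the factor $e^{\sum_i\theta_{\nu_i}}$ is cancelled by the operators $\cT_{\nu_i}$. For $\lambda\in I^c$ and $|z|\le1/5$, it is cancelled by $\Psi^{-1}$. The other atoms are not near $B$, so we may restore their weights. A constant factor does not change the Jacobi coefficients, and \eqref{transl} follows.

\textbf{Step 3: change of measure.} Given the $x_i$, the process $\Psi^{-1}\Pi$ is Poisson with intensity $(\partial_y\Psi)\Lambda$. Since $\int\chi_i'=0$ and the $\chi_i'$ have disjoint supports, its law has density $\prod_{i\in\mathsf S}\cR_i^{\nu_i}$ with respect to the law of $\Pi$, where
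\[
\cR_i^\nu=\prod_{x\in\Pi,\ \lambda\in I^c}\Big(1+\frac{\theta_\nu(\lambda)\chi_i'(z)}{|d(\lambda)|}\Big)\ge0.
\]
We have $\E\cR_i^\nu=1$ and, by \eqref{gap},
\[
\E(\cR_i^\nu)^2=\exp\Big(\int\chi_i'(z)^2\di z\int_{I^c}\frac{\rho\,\theta_\nu^2}{|d|}\di\lambda\Big)=1+O_\prec(1/t).
\]
These densities do not depend on the points in the boxes. Define
\[
\cZ_i=\frac1{\Lambda(\cB_i)}\sum_{(\nu,y)\in\Pi\cap\cB_i}\cR_i^\nu,\qquad
\mathcal A_i=\frac1{\Lambda(\cB_i)}\sum_{(\nu,y)\in\Pi\cap\cB_i}\cR_i^\nu\,(\cT_\nu-1).
\]
Here $\mathcal A_i$ is an operator with random coefficients, which acts on $u_{N+n}$ only. Taking the expectation in \eqref{transl}, and applying the Mecke formula in each box, we obtain
\begin{equation}\label{prod}
\E\big[u_{N+n-|\mathsf S|}(\mu_t)\,u'_N(\mu)\big]\approx\E\Big[u'_N(\mu)\Big(\prod_{i\in\mathsf S}(\cZ_i+\mathcal A_i)\,u_{N+n}\Big)(\mu_t)\Big].
\end{equation}
The variables $\cZ_i$ depend on disjoint regions, so they are independent. They have mean $1$, and
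\[
\Var\,\cZ_i\le\Lambda(\cB_i)^{-1}\sup_\nu\E(\cR_i^\nu)^2+\sup_\nu\Var\,\cR_i^\nu\prec1/t.
\]

\textbf{Step 4: differences in space.} We sum \eqref{prod} over $\mathsf S$ with the signs $(-1)^{|\mathsf S|}$. By \eqref{Sk},
\[
\nabla^mS_{u,u'}(n,t)\approx\E\Big[u'_N(\mu)\Big(\prod_{i=1}^m(1-\cZ_i-\mathcal A_i)\,u_{N+n}\Big)(\mu_t)\Big].
\]
Expanding the product and using Lemma \ref{lem:analytic}, the integrand is at most
\[
|u'_N(\mu)|\,\Omega\prod_{i=1}^m\big(|1-\cZ_i|+C\eta\cZ_i\big).
\]
By independence, the last product has $L^2$ norm $\prec\eta^m$. The Cauchy--Schwarz inequality gives $\nabla^mS_{u,u'}\prec\eta^m$.

\textbf{Step 5: derivatives in time.} Let $h=t^{-m}$. We repeat the argument without adding any point, and with $\theta(\lambda)=h(\lambda-\lambda^*)$ in place of $\theta_\nu$. Since $e^{-k\theta}\mu_t$ is proportional to $\mu_{t+kh}$, relation \eqref{transl} holds with $u_{N+n}(\mu_{t+|\mathsf S|h})$ on the right-hand side. Now $\cZ_i=\cR_i$, $\mathcal A_i=\cR_i(\cT-1)$, $\|\cR_i-1\|_2\prec h/\sqrt t$, and $|\theta|\le h\eta$ on $I$. Hence the $m$-th time difference of $S_{u,u'}$ with step $h$ is $\prec h^m\eta^m$. By stationarity and \eqref{toda}, $\partial_t^{m+1}S_{u,u'}$ is bounded. Therefore $|\partial_t^mS_{u,u'}|\prec\eta^m+h$, and we conclude.
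\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The sites $|n|>t\Theta$ are covered by \eqref{outside} below and by the decay of $F_{u,u'}$. So we assume $|n|\le t\Theta$, and we keep the notation of Section \ref{sec:geom}. We set
\[
T=t^{1/2-2\eps}.
\]
We split the proof into four lemmas.

\subsection{Averaging}

Let $m\ge4/\eps$. Fix $\phi\in C_c^\infty(-1,1)$ with integral $1$, whose moments of order $1,\dots,m-1$ vanish. For $X\in\{A,B\}$, let
\[
\varphi_X(j,s)=T^{-2}\phi\Big(\frac{j-j_X}T\Big)\phi\Big(\frac{s-s_X}T\Big).
\]
By Poisson summation, the discrete moments of $T^{-1}\phi(\cdot/T)$ agree with the continuous ones up to negligible errors. Let $\bar u_B=\sum_j\int\varphi_B(j,s)u_j(s)\di s$, computed with $\hL$. We define $\bar u_A$ in the same way from $\varphi_A$ and $u'$. By Taylor's formula in time, Newton's formula in space and Theorem \ref{thm:smooth},
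\begin{equation}\label{avg}
S_{u,u'}(n,t)=\Cov(\bar u_A,\bar u_B)+O(t^{-2}).
\end{equation}

Let $k_X$ be the index of the observable at $X$, and write $f^X=f_{k_X}$. If this observable is a field, we set $\omega_X(j,s)=\varphi_X(j,s)-\varphi_X(j+1,s)$ and $\iota_X=0$. If it is a current, we set $\omega_X(j,s)=\partial_s\varphi_X(j+1,s)$ and $\iota_X=1$. We use the notation
\[
\langle G\rangle_X=\sum_j\int\omega_X(j,s)\,G_j(s)\,\di s.
\]
By \eqref{heights}, $\bar u_X=\langle H^{[k_X]}\rangle_X$. Moreover,
\begin{equation}\label{omega}
|\omega_X|\le CT^{-3},\qquad\sum_j\int|\omega_X|\,\di s\le\frac CT,\qquad\langle1\rangle_X=0,\qquad\langle j\gamma-sf_1\rangle_X\approx\gamma\,v^{\iota_X}.
\end{equation}
In particular, by \eqref{conc},
\begin{equation}\label{tameavg}
\langle G\rangle_X\prec T^{-3/2}\qquad\text{for every tame }G.
\end{equation}

Define
\[
\xi_X(x)=\langle\pi(x,\cdot)\rangle_X,\qquad M_X=\cI(f^X\xi_X).
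\]
By \eqref{far} and $\langle1\rangle_X=0$, the function $\xi_X$ is negligible unless $x$ is near $X$, where $\varpi=1$. We use repeatedly the identity
\begin{equation}\label{logistic}
\int_\R\big(\varsigma(y+Y)-\varsigma(y+Y')\big)\di y=Y-Y',
\end{equation}
in which the integrand has constant sign. Together with \eqref{omega} and Proposition \ref{prop:Y}(iii), it gives
\begin{equation}\label{xi}
|\xi_X|\le\frac CT,\qquad\int|\xi_X|\,\di y\prec1,\qquad\int\xi_X\,\di y=\langle Y(\lambda)\rangle_X.
\end{equation}
By \eqref{DY},
\begin{equation}\label{Dxi}
D_{x'}\xi_X(x)=\Big\langle\varsigma\big(y+Y+\log(1-\pi(x')c^2)\big)-\varsigma(y+Y)\Big\rangle_X,
\end{equation}
where $Y=Y(\lambda)$ and $c=c(\lambda,\lambda')$. Hence, by Proposition \ref{prop:Y}(i),
\begin{equation}\label{Dxi2}
\int\sup_{y'}|D_{x'}\xi_X(x)|\,\di y\prec\frac{1+|\log|\lambda-\lambda'||}T.
\end{equation}

\begin{lemma}\label{lem:dec}
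We have $\bar u_X-\E\bar u_X\approx M_X-\cE_X$, where $\cE_X\prec T^{-3/2}$. Here $\cE_X$ is a bounded function of the variables $(\hat a_j(s),\hat r_j(s))$ with $|j-j_X|,|s-s_X|\le2T$, and it is $e^{t^{1/3}}$-Lipschitz for the supremum norm.
\end{lemma}

\begin{proof}
By \eqref{height} and \eqref{xi}, $M_X\approx\langle H^{f^X}-\int\rho f^XY\di\lambda\rangle_X$. By Proposition \ref{prop:Y}(ii), this equals $\bar u_X+\langle U\rangle_X$ plus a constant. Let $\cE_X=\langle\widetilde U\rangle_X$, where we take $\beta=1/4$ and use the hatted variables. The constant is identified from $\E M_X=0$ and $\E\cE_X\approx0$. The bound on $\cE_X$ is \eqref{tameavg}.
\end{proof}

\subsection{The error terms}

\begin{lemma}\label{lem:cross}
$|\E[M_B\cE_A]|+|\E[M_A\cE_B]|\prec T^{-3/2}\big((\eta/T)^{1/2}+t^{-1/2}\big)$.
\end{lemma}

\begin{proof}
We treat the first term; the second one follows by exchanging $A$ and $B$. We split $M_B=M^{\rm in}+M^{\rm out}$ according to whether $\lambda\in I$ or $\lambda\in I^c$. By \eqref{iso}, \eqref{xi} and \eqref{Dxi2},
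\[
\E(M^{\rm in})^2\prec\eta/T+\eta^2/T^2.
\]
So the contribution of $M^{\rm in}$ is bounded by the Cauchy--Schwarz inequality.

By \eqref{dual}, $\E[M^{\rm out}\cE_A]=\E\int_{\lambda\in I^c}f^B\xi_B\,D_x\cE_A\,\di\Lambda$, and only the points $x$ near $B$ matter. If $\lambda<\lambda^*$, such a point is right of $A$, so $D_x\cE_A$ is negligible by Lemmas \ref{lem:far}(a) and \ref{lem:dec}.

If $\lambda>\lambda^*$, the point is left of $A$. By Lemma \ref{lem:far}(b), up to a negligible error, $D_x\cE_A$ takes the same value at all the points left of $A$ with the same $\lambda$. So we may move the integration in $y$ to the region
\[
\cB=\{\lambda>\lambda^*+\eta,\ y\text{ in the middle third of }(y_A(\lambda),y_B(\lambda))\}.
\]
Using \eqref{xi}, and \eqref{dual} once more, we get
\[
\E[M^{\rm out}\cE_A]\approx\E[\cI(\zeta)\,\cE_A],\qquad\zeta(x)=\frac{3f^B(\lambda)}{|d(\lambda)|}\,\langle Y(\lambda)\rangle_B\,\one_\cB(x).
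\]
The points of $\cB$ are right of $B$. By \eqref{DY} and \eqref{far}, $D_{x'}\zeta(x)$ is therefore negligible for $x'\in\cB$, and so is the second term in \eqref{iso}. Hence
\[
\E\,\cI(\zeta)^2\prec\int_{I^c}\frac{\di\lambda}{|d(\lambda)|}\prec\frac1t,
\]
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

It remains to compute $\E[M_AM_B]$ by \eqref{iso}. We first bound the second term of that formula.

\begin{lemma}\label{lem:trace}
$\displaystyle\E\iint f^A(\lambda)f^B(\lambda')\,D_{x'}\xi_A(x)\,D_x\xi_B(x')\,\Lambda(\di x)\Lambda(\di x')\prec\eta T^{-2}+T^{-3}$.
\end{lemma}

\begin{proof}
By \eqref{Dxi2}, the pairs with $\lambda\in I$ or $\lambda'\in I$ contribute $\prec\eta T^{-2}$. The pairs with $|\lambda-\lambda'|\le e^{-t^{1/4}}$ give a negligible contribution.

For the other pairs, the logarithm in \eqref{Dxi} is w.o.p.\ at most $\sqrt t$ in absolute value. So, by \eqref{far}, only $x$ near $A$ and $x'$ near $B$ matter. If $\lambda'<\lambda^*$, then $x'$ is right of $A$, and $D_{x'}\xi_A(x)$ is negligible. If $\lambda>\lambda^*$, then $x$ is right of $B$, and $D_x\xi_B(x')$ is negligible.

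In the remaining case $\lambda<\lambda^*<\lambda'$, the point $x'$ is left of $A$ and $x$ is left of $B$. We may then replace $\pi$ by $1$ in \eqref{Dxi}, in both factors. The integral over $(y,y')$ factorizes, and by \eqref{logistic} it equals
\[
\langle\log(1-c^2)\rangle_A\,\langle\log(1-c^2)\rangle_B
\]
up to a negligible error. Since $|\lambda-\lambda'|\ge2\eta$, this product is $\prec T^{-3}$ by Proposition \ref{prop:Y}(i) and \eqref{tameavg}.
\end{proof}

\subsection{The main term}

\begin{lemma}\label{lem:mainterm}
$\displaystyle\E\int f^Af^B\xi_A\xi_B\,\di\Lambda=\frac1tF_{u,u'}\Big(\frac nt\Big)+O_\prec\big(\eta T^{-3/2}+\eta^{4/3}t^{1/2}T^{-2}\big)$.
\end{lemma}

\begin{proof}
For $\lambda\in I^c$ no point is near both $A$ and $B$, so only $\lambda\in I$ matters. Let
\[
\Xi_X(w)=\big\langle\one\{w+(j-j_X)\gamma(\lambda^*)-(s-s_X)f_1(\lambda^*)>0\}\big\rangle_X,\qquad\Phi(z)=\int\Xi_A(w)\,\Xi_B(w+z)\,\di w.
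\]
These functions are deterministic. By \eqref{omega}, $\Xi_X$ is $O(1/T)$, has total variation $O(1/T)$, and is supported in $|w|\le CRT$. Moreover, $\int\Xi_X\approx(\gamma v^{\iota_X})(\lambda^*)$. Thus $\Phi$ is supported in $|z|\le CRT$, has Lipschitz constant $O(T^{-2})$, and satisfies
\begin{equation}\label{Phi}
|\Phi|\prec\frac1T,\qquad\int\Phi\approx\big(\gamma^2v^{\iota_A+\iota_B}\big)(\lambda^*).
\end{equation}

Let $\lambda\in I$, and note that $\eta T\le1$. By Proposition \ref{prop:Y}(iii), on the support of $\omega_X$,
\[
Y_j(\lambda,s)=Y_X(\lambda)+(j-j_X)\gamma(\lambda^*)-(s-s_X)f_1(\lambda^*)+O_\prec(\sqrt T).
\]
Hence $\int|\xi_X(x)-\Xi_X(y+Y_X(\lambda))|\,\di y\prec T^{-1/2}$. With $Z=Z_B-Z_A$ we have $Y_B-Y_A=d+Z$, and therefore
\[
\int\xi_A\xi_B\,\di y=\Phi\big(d(\lambda)+Z(\lambda)\big)+O_\prec(T^{-3/2}).
\]
After integration over $I$, the error is $\prec\eta T^{-3/2}$.

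We now freeze $\lambda$. By Proposition \ref{prop:Y}(iv) and Taylor's formula,
\[
\big\|d(\lambda)+Z(\lambda)-d'(\lambda^*)(\lambda-\lambda^*)-Z(\lambda^*)\big\|_2\prec t^{1/2}\eta^{1/3}+t\eta^2\prec t^{1/2}\eta^{1/3}.
\]
Making this replacement inside $\Phi$ costs $\prec\eta\,T^{-2}\,t^{1/2}\eta^{1/3}$. Replacing $\rho f^Af^B$ by its value at $\lambda^*$ costs $\prec\eta^2/T$, which is smaller. We are left with
\[
(\rho f^Af^B)(\lambda^*)\ \E\int_I\Phi\big(d'(\lambda^*)(\lambda-\lambda^*)+Z(\lambda^*)\big)\,\di\lambda.
\]
Since $|Z(\lambda^*)|\le\Delta$ w.o.p.\ and $|d'(\lambda^*)|\eta\ge100\Delta$, the argument of $\Phi$ runs through the whole support of $\Phi$. So the integral equals $\int\Phi/|d'(\lambda^*)|$, whatever the value of $Z(\lambda^*)$. Finally $|d'(\lambda^*)|=t(\gamma v')(\lambda^*)$, and \eqref{Phi} gives \eqref{profile}.
\end{proof}

We can now conclude. By \eqref{avg} and Lemma \ref{lem:dec},
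\[
S_{u,u'}(n,t)=\E[M_AM_B]-\E[M_A\cE_B]-\E[M_B\cE_A]+\E[\cE_A\cE_B]+O(t^{-2}),
\]
and $\E[\cE_A\cE_B]\prec T^{-3}$. We apply \eqref{iso} and Lemmas \ref{lem:cross}--\ref{lem:mainterm}. The largest error is $\eta^{4/3}t^{1/2}T^{-2}\le t^{-7/6+6\eps}$, and all the others are $\prec t^{-5/4+5\eps}$. Since $\eps$ is arbitrary, Theorem \ref{thm:main} is proved.\qed

\section{Technical Results}\label{sec:tech}

\subsection{Proof of Proposition \ref{prop:couple}}

By stationarity and \eqref{toda},
\begin{equation}\label{sup}
\E\sup_{|s|\le2t}e^{(a_j(s)^2+b_j(s)^2)/8}\le C(1+t).
\end{equation}
So w.o.p.\ $|a_j(s)|,b_j(s)\le\log t$ for $|j|\le4N$ and $|s|\le2t$. At any fixed time, w.o.p.\ we also have $|r_j|\le\Theta$ for these $j$.

\textbf{Time zero.} Let $\sigma$ be the spectral measure, at the first site, of the restriction of $L(0)$ to $[1,\infty)$. By \cite{NTT}, $\sigma$ is a Dirichlet process with base measure $\rho(\lambda)\di\lambda$. The variable $b_0^2$ is an independent Gamma variable of parameter $\alpha=\int\rho$. Hence $\mu^\infty=b_0^2\sigma$ is a Gamma process \cite[Chapter 9]{Kin}. That is, $\mu^\infty=\sum e^y\delta_\lambda$ for a Poisson process on $\R^2$ with intensity $\rho(\lambda)e^{-e^y}\di\lambda\di y$.

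We can couple this process with $\Pi$ so that w.o.p.\ they have the same points in $\{y\ge-N^2\}$. Then $\mu$ and $\mu^\infty$ differ only by the anchors and by the points with $y<-N^2$. By Markov's inequality, w.o.p.
\[
\int(|\lambda|+3R)^{6N+4}\,|\mu-\mu^\infty|(\di\lambda)\le e^{-N^2+N^{3/2}}.
\]
By the three-term recurrence, w.o.p.\ the orthonormal polynomials $p_j^\infty$ of $\mu^\infty$ with $j\le3N+1$ are bounded by $e^{2N\Theta}(|\lambda|+3R)^j$. Therefore the matrices $(\int p_i^\infty p_j^\infty\di\mu)$ and $(\int\lambda p_i^\infty p_j^\infty\di\mu)$ are within $e^{-N^2/2}$ of the identity and of $L(0)$, respectively. After Gram--Schmidt orthonormalization, we find that the entries of $\hL(0)$ and $L(0)$ with $j\le3N$ differ by at most $e^{-N^2/3}$. Since $b_j\ge e^{-\Theta}$, the claim holds at $s=0$.

\textbf{Other times.} Consider two solutions of \eqref{toda} that are bounded by $R$ on an interval of sites. Inside this interval, their difference $\mathsf d_j=|a_j-\hat a_j|+|b_j-\hat b_j|$ satisfies
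\begin{equation}\label{gronwall}
\mathsf d_j(s)\le\mathsf d_j(0)+CR\,\Big|\int_0^s\max_{|i-j|\le1}\mathsf d_i(s')\,\di s'\Big|.
\end{equation}
For $N/2\le j\le2N+1$, we iterate this bound $k=\lfloor N/3\rfloor$ times. Since $Rt=o(N)$,
\[
\mathsf d_j(s)\le2e^{CRt-N^2/3}+CR\,\frac{(CRt)^k}{k!}\le e^{-2N}.
\]
The bound on $\hat r_j-r_j$ follows from $\dot r_j=a_{j+1}-a_j$.\qed

\medskip
The same argument handles distant sites. Let $|n|>t\Theta$, and resample the initial data on $|j|\le|n|/2$. The new solution is stationary and independent of $u'_0(0)$. By \eqref{sup}, outside an event of probability $O(|n|^{-D})$, both solutions are bounded by $\log|n|$ on the sites $|j|\le2|n|$ up to time $t$. We apply \eqref{gronwall} with $\log|n|$ in place of $R$, and iterate it $\lfloor|n|/3\rfloor$ times. Since $t\log|n|=o(|n|)$, the two solutions differ by $O(e^{-|n|})$ near $(n,t)$. Hence, for every $D$,
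\begin{equation}\label{outside}
|S_{u,u'}(n,t)|\le C_D|n|^{-D}\qquad\text{for }|n|>t\log^2t.
\end{equation}

\subsection{Proof of Proposition \ref{prop:Y}}

For a finite interval $V\subset\Z$, let $L_V$ be the restriction of $L$ to $V$, and let $G_V=(\lambda-L_V)^{-1}$. We denote the standard basis vectors by $\mathbf e_j$. We need the following localization estimate, which is of a standard type \cite{AM,Sch}. We include a proof in Appendix \ref{app:green}.

\begin{lemma}\label{lem:green}
In thermal equilibrium, uniformly in $\lambda\in\R$, in $V$ and in $i\in V$,
\[
\PP(\|G_V\|\ge z)\le C|V|/z,\qquad\E|G_V(i,j)|^{1/2}\le Ce^{-c(j-i)}\quad\text{for }j=\max V.
\]
\end{lemma}

The three-term recurrence reads $(\lambda-\hL_j)\mathbf p=\hat b_jp_j\mathbf e_j$. So $\mathbf p=\hat b_jp_jg_j$, where $g_j=(\lambda-\hL_j)^{-1}\mathbf e_j$, and $\|g_j\|\ge1/(2R)$. It follows that
\begin{equation}\label{ing}
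\ell_j=\log\Big(1+\frac1{\hat b_j^2\|g_j\|^2}\Big),\qquad\kappa_j=-\frac{g_j(j)}{\|g_j\|^2},\qquad c_j^2=\frac{(g_j(\lambda)\cdot g_j(\lambda'))^2}{\|g_j(\lambda)\|^2\|g_j(\lambda')\|^2}.
\end{equation}
In particular, $0\le\ell_j\le\log(1+4R^2\hat b_j^{-2})$. Since $p_j^2=\det(\lambda-\hL_j)^2e^{\hat q_{j+1}}$, we also have
\begin{equation}\label{thouless}
Y_j(\lambda,s)=-s\lambda+2\log|\det(\lambda-\hL_j)|+\hat q_{j+1}+\log\big(\hat b_j^2\|g_j\|^2\big).
\end{equation}

\textbf{Step 1: $g_j$ is local.} Let $W=\lceil\log^3t\rceil$, and let $\tilde g_j=G_{(j-W,j]}\mathbf e_j$ be computed from the stationary lattice at time $s$. We claim that for fixed $\lambda$, $j$ and $s$, w.o.p.
\begin{equation}\label{local}
\|g_j-\tilde g_j\|\le e^{-cW}.
\end{equation}
Let $V=(i,j]$, with $i=0$ if $s=0$, and $i=\lceil N/2\rceil$ otherwise. By Lemma \ref{lem:green}, w.o.p.\ $\|G_V\|\le e^\Theta$. Moreover, $G_V\mathbf e_j$ and $\tilde g_j$ decay exponentially at distance at least $W/2$ from $j$. By the resolvent identity, $\|G_V\mathbf e_j-\tilde g_j\|\le e^{-cW}$. By Proposition \ref{prop:couple}, $\widehat G_V=(\lambda-\hL_V)^{-1}$ is within $e^{-N/2}$ of $G_V$.

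For $s=0$ we have $g_j=\widehat G_V\mathbf e_j$, which proves \eqref{local}. It also proves that
\begin{equation}\label{growth}
K_{\lceil N/2\rceil}\le e^{-cN}K_j\qquad\text{for }j\ge3N/4.
\end{equation}
Since $|\kappa|\le2R$ and $Rt=o(N)$, this bound persists for all $|s|\le2t$, with a smaller $c$. For $s\ne0$, the recurrence on $V$ gives
\[
\mathbf p|_V=\hat b_jp_j\widehat G_V\mathbf e_j+\hat b_ip_{i-1}\widehat G_V\mathbf e_{i+1}.
\]
By \eqref{growth}, the last term and the part of $\mathbf p$ outside $V$ are both $O(e^{-cN})\|\mathbf p\|$. So $p_j\neq0$ and $g_j=\widehat G_V\mathbf e_j+O(e^{-cN})$, and \eqref{local} follows.

From \eqref{growth}, $Y_1(\lambda,0)=-\log\mu(\R)$ and the bounds on $\ell$ and $\kappa$, we also obtain that w.o.p.
\begin{equation}\label{apriori}
cN\le Y_X(\lambda)\le CN\Theta\qquad\text{at bulk points}.
\end{equation}
The upper bound holds simultaneously for all $|\lambda|\le R$.

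\textbf{Step 2: proof of (i).} Let $\mathbf w$ be the component of $\mathbf p(\lambda')$ orthogonal to $\mathbf p(\lambda)$. On the first $j-1$ sites, $(\hL_j-\lambda)\mathbf w=(\lambda'-\lambda)\mathbf p(\lambda')$. Hence
\[
1-c_j^2=\frac{\|\mathbf w\|^2}{K_j(\lambda')}\ge\frac{(\lambda-\lambda')^2}{4R^2}\,e^{-\ell_{j-1}(\lambda')},
\]
which is the first claim of (i).

Now let $|\lambda-\lambda'|\ge1/t$. Consider the set of configurations on $(j-W,j]$ such that:
\begin{itemize}
\item $|a|,b\le R$ and $|r|\le\Theta$;
\item the resolvents at $\lambda$ and at $\lambda'$ have norm at most $e^\Theta$;
\item $1-c^2\ge e^{-3\Theta}$, where $c$ is computed from $\tilde g_j$.
\end{itemize}
W.o.p.\ the actual configuration lies in this set. On it, the quantities $\ell$, $\kappa$, $\log(1-c^2)$ and $\log(b^2\|\tilde g\|^2)$, computed from $\tilde g_j$ as in \eqref{ing}, are $O(R)$. By the resolvent identity they are $e^{C\Theta}$-Lipschitz. We extend them to all configurations with the same bounds. By \eqref{local}, the quantities $\ell_j$, $\kappa_j$ and $\log(1-c_j^2)$ are tame. So is $\int_{-R}^R\rho f\log(\hat b_j^2\|g_j\|^2)\di\lambda$ for every $f\in\cP$. For the latter, the exceptional events are controlled by the bound $\|g_j\|\le1/\mathrm{dist}(\lambda,\mathrm{spec}\,\hL_j)$, whose logarithm has all powers integrable in $\lambda$.

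\textbf{Step 3: proof of (ii).} Let $f\in\cP$ and $\psi=\cV(\rho f)\in\cP$. We first show that $H^\psi_j-\Tr\,\psi(\hL_j)$ is tame. By Jackson's theorem, on $[-3R,3R]$ we can approximate $\psi$, with a negligible error, by a polynomial $P$ of degree $D\le t^{\beta/2}$. In the sum
\[
\sum_{i\le j}\big(P(\hL)_{i,i}-P(\hL_j)_{i,i}\big)
\]
only the terms with $i>j-D$ are nonzero, and they involve only the entries within distance $2D$ of $j$. On the configurations with $|a|,b\le R$, this sum is $\prec D$, and its Lipschitz constant is polynomial in $t$. This proves the claim.

We integrate \eqref{thouless} against $\rho f$ on $[-R,R]$. The tails $|\lambda|>R$ of the integrals of $\rho f$ are negligible, so we obtain
\begin{equation}\label{cobound}
H^f_j-\int_{-R}^R\rho f\,Y_j\,\di\lambda=H^{f-\cV(\rho f)}_j-\hat q_{j+1}\int\rho f+s\int\lambda\rho f+U_j(s),
\end{equation}
where $U_j\approx H_j^\psi-\Tr\,\psi(\hL_j)-\int_{-R}^R\rho f\log(\hat b_j^2\|g_j\|^2)\di\lambda$ is tame. Taking $f=f_k$ and using \eqref{dress} gives (ii).

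\textbf{Step 4: the means of $\ell$ and $\kappa$.} Let $\ell^W$ and $\kappa^W$ be given by \eqref{ing}, with the stationary variables and with $\tilde g_j$ in place of $g_j$. Since $\|\tilde g_j\|^{-1}\le|\lambda-a_j|+b_{j-1}$, their moments grow at most polynomially in $\lambda$, uniformly in $W$. By Lemma \ref{lem:green} and the resolvent identity, their means converge exponentially fast as $W\to\infty$. The limits $\bar\ell(\lambda)$ and $\bar\kappa(\lambda)$ are continuous functions of polynomial growth. By \eqref{local}, $\E\ell_j\approx\bar\ell$ and $\E\kappa_j\approx\bar\kappa$.

By \eqref{height}, \eqref{logistic}, \eqref{apriori} and the Mecke formula, for $f\in\cP$ and bulk points $X,X'$,
\begin{equation}\label{mean}
\E\big[H^f_X-H^f_{X'}\big]\approx\int_{-R}^R\rho f\,\E[Y_X-Y_{X'}]\,\di\lambda.
\end{equation}
We take the mean increment of \eqref{cobound} from $(N,0)$ to $(N+1,0)$, and then from $(N,0)$ to $(N,1)$. We use \eqref{mean} on both sides and let $t\to\infty$. Since $f$ is arbitrary and $\cV$ is symmetric, we get
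\[
\bar\ell-\cV(\rho\bar\ell)=\E r_0,\qquad\bar\kappa-\cV(\rho\bar\kappa)=-\lambda.
\]
Taking $f=1$ in \eqref{mean} gives $\int\rho\bar\ell=1$ and $\int\rho\bar\kappa=0$. By the uniqueness in Lemma \ref{lem:rho}(b), $\bar\ell=\gamma$ and $\bar\kappa=-f_1$.

\textbf{Step 5: proof of (iii) and (iv).} At a fixed time, the increments of $Z$ in $j$ are sums of the centred tame variables $\ell_i-\gamma$. So they are bounded by \eqref{conc}. At time $0$ we can start from the site $1$, because the first $\sqrt t$ terms and $Y_1$ contribute $\prec\sqrt t$. This gives $Z_{(j,0)}\prec\sqrt N\prec\sqrt t$.

For the increments in time, let $k=1+\lfloor|s-s'|\rfloor$. Comparing $Y_j$ with the average of $Y_j,\dots,Y_{j+k-1}$, we find
\[
Z_{(j,s)}-Z_{(j,s')}=\sum_{i=0}^{k-1}\frac{k-1-i}k\big(\ell_{j+i}(s')-\ell_{j+i}(s)\big)+\frac1k\int_{s'}^s\sum_{i=0}^{k-1}\big(\kappa_{j+i}(s'')+f_1\big)\,\di s''.
\]
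By \eqref{conc}, both terms are $\prec\sqrt k$. This proves (iii).

For (iv), we subtract these formulas at $\lambda$ and at $\lambda'$, and replace $\ell,\kappa$ by $\ell^W,\kappa^W$. The summands are then $W$-dependent and centred up to negligible errors. So it suffices to show that, with $h=|\lambda-\lambda'|+1/t$,
\[
\|\ell^W(\lambda)-\ell^W(\lambda')\|_2+\|\kappa^W(\lambda)-\kappa^W(\lambda')\|_2\prec h^{1/3}.
\]
We may assume that $h$ is small. Outside an event of probability $CWh^{2/3}$, the resolvent $G_{(j-W,j]}(\lambda')$ has norm at most $h^{-2/3}$. In that case, $\|\tilde g_j(\lambda')-\tilde g_j(\lambda)\|\le h^{1/3}\|\tilde g_j(\lambda)\|$. By \eqref{ing}, $\ell^W$ then changes by $O(h^{1/3})$, and $\kappa^W$ by $O(h^{1/3}/\|\tilde g_j\|)$. On the exceptional event we use $\ell^W,\kappa^W\prec1$ and H\"older's inequality.\qed

\section{Conclusion and Outlooks}\label{sec:concl}

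We proved that the correlations of all the conserved fields and currents of the thermal Toda lattice follow the prediction of Generalized Hydrodynamics at every site, for every temperature and pressure. The high-temperature $\beta$-ensemble plays two roles here: its density determines the profile, and its spectral weights provide the Poisson process that drives the proof.

Some questions remain open. We do not expect the exponent $7/6$ to be optimal. Theorem \ref{thm:main} should extend to arbitrary local observables, for which we only have Theorem \ref{thm:smooth}; this would require an analogue of Proposition \ref{prop:Y}(ii). We also do not treat Generalized Gibbs Ensembles with other potentials. Besides the independence of the entries, our proof uses that $v(\lambda)=n/t$ has a single solution, which need not hold in general. Finally, it would be interesting to adapt the method to the other pairs of integrable systems and $\beta$-ensembles considered in \cite{MM}.

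\appendix

\section{Proof of Lemma \ref{lem:rho}}\label{app:rho}

\textit{Proof of (a).} Let $E=1/\rho$. We write the squared modulus in \eqref{rho} as a double integral over $(x_1,x_2)$, and use the variables $d=x_1-x_2$ and $s=x_1x_2$. The Jacobian factor is
\[
(d^2+4s)^{-1/2}=(2\pi)^{-1/2}\int_0^\infty z^{-1/2}e^{-z(d^2+4s)/2}\di z.
\]
We integrate over $d$ and $s$, and substitute $x^2=z/(1+z)$. This gives
\[
E(\lambda)=\sqrt{8\pi}\int_0^1e^{\lambda^2x^2/2}\,e^{-\alpha\mathsf b(x)}\,\frac{\di x}{1-x^2},\qquad\mathsf b(x)=\log\frac{1+x^2}{1-x^2}.
\]
In particular, $E\ge ce^{\lambda^2/4}$. Denote by $[\,\cdot\,]$ the mean with respect to the normalized integrand. Then
\[
\gamma=[\mathsf b],\qquad f_1=\lambda[x^2].
\]
The mean of an increasing function of $x$ is nondecreasing in $|\lambda|$. Applying this to $\mathsf b$, $x^2$ and $\mathsf b-2x^2$, we obtain for $\lambda\ge0$
\begin{equation}\label{lower}
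\gamma\ge c,\qquad c\lambda\le f_1\le\lambda,\qquad\lambda\gamma-2f_1\ge c\lambda.
\end{equation}
Restricting the integral to $1-x\le(2+|\lambda|)^{-2}$ shows that $E\ge ce^{\lambda^2/2}(2+|\lambda|)^{-2\alpha}$. Hence $[e^{\alpha\mathsf b/2}]\le C(2+|\lambda|)^{2\alpha}$, and Jensen's inequality gives $\gamma\le C\log(2+|\lambda|)$. The derivatives of $\gamma$ and $f_1$ are polynomials in $\lambda$ and in the means $[x^{2i}]$, $[\mathsf bx^{2i}]$. So both functions are in $\cP$.

\medskip
\textit{Proof of (b).} If $g$ is the difference of two solutions, then $\int\rho g=0$ and $\int\rho g^2=\int\rho g\,\cV(\rho g)$. The logarithmic kernel is negative definite on measures of zero mass, so $g=0$.

Differentiating \eqref{tba} in $\alpha$ shows that $f_0=-\gamma$. For a polynomial $P$, let $f=(P\rho)'/\rho=P'-Pf_1\in\cP$. Then $\int\rho f=0$, and the $\lambda$-derivative of \eqref{tba} gives
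\[
f-\cV(\rho f)=P'-\lambda P+2\int\frac{P(\lambda)-P(x)}{\lambda-x}\rho(x)\di x.
\]
The right-hand side is a polynomial of degree $\deg P+1$. So for $k\ge1$ we can choose $P$ of degree $k-1$ such that it equals $\lambda^k$ plus a constant. For $k=1$ and $k=2$, we find $P=-1$ and $P=-\lambda$.

\medskip
\textit{Proof of (c).} Let $w(\lambda)=e^{\lambda^2/4}\int_0^\infty x^{\alpha-1}e^{-x^2/2+i\lambda x}\di x$, so that $E=\sqrt{2\pi}\,|w|^2/\Gamma(\alpha)$. An integration by parts gives $w''=\mathsf qw$, where $\mathsf q=\lambda^2/4+1/2-\alpha$. The Wronskian $\mathrm{Im}(\bar ww')$ is constant, and it equals $\sqrt{\pi/2}\,\Gamma(\alpha)$ by the duplication formula at $\lambda=0$. Therefore
\begin{equation}\label{ermakov}
2EE''-(E')^2-4\mathsf qE^2=4\pi^2,\qquad E'''=4\mathsf qE'+\lambda E.
\end{equation}
Let $B=-\partial_\alpha E=\gamma E$. Then $v=E'/B$ and $v'=\mathcal W/B^2$, where $\mathcal W=E''B-E'B'$. Differentiating \eqref{ermakov} in $\alpha$ yields
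\[
\mathcal W/E=2E+4\mathsf qB-B'',\qquad B'''=4\mathsf qB'+\lambda B+4E'.
\]
Combining the two equations and using \eqref{lower}, we obtain for $\lambda\ge0$
\[
(\mathcal W/E)'=\lambda B-2E'=E\,(\lambda\gamma-2f_1)\ge c\lambda E\ge cE'.
\]
Since $\mathcal W(0)=E''(0)B(0)>0$, it follows that $\mathcal W\ge cE^2$, that is $v'\ge c\gamma^{-2}$. The function $v$ is odd, and the remaining claims follow from \eqref{lower} and (a).\qed

\section{Proof of Lemma \ref{lem:green}}\label{app:green}

The first bound is Wegner's estimate. It holds because the diagonal entries are independent, have a bounded density, and are independent of the off-diagonal ones.

For the second bound, let $\mathsf m_\lambda(k)=\E|G_{[1,k]}(1,k)|^{1/2}$. By the Schur complement formula, $G_V(i,i)=1/(z-a_i)$ with $z$ independent of $a_i$. So the mean of $|G_V(i,i)|^{3/4}$ over $a_i$ is bounded by a constant. In the same way, averaging over $a_1+a_k$, which is independent of $a_1-a_k$, shows that $\E|G_{[1,k]}(1,k)|^{3/4}\le C$ uniformly in $k$ and $\lambda$.

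Cramer's rule gives, for $1<i<k$,
\[
G_{[1,k]}(1,k)=G_{[1,i-1]}(1,i-1)\;b_{i-1}\,G_{[1,k]}(i,i)\,b_i\;G_{[i+1,k]}(i+1,k).
\]
Averaging first over $a_i$, we obtain
\begin{equation}\label{submult}
\mathsf m_\lambda(k+k'+1)\le C_0\,\mathsf m_\lambda(k)\,\mathsf m_\lambda(k').
\end{equation}
Similarly, $G_V(i,j)=G_V(i,i)\,b_i\,G_{(i,j]}(i+1,j)$ for $i<j=\max V$. So it suffices to show that $\mathsf m_\lambda(k)$ decays exponentially, uniformly in $\lambda$.

Let $\psi$ solve $L\psi=\lambda\psi$ with $\psi_0=0$ and $\psi_1=1$. Then
\[
1/G_{[1,k]}(1,k)=(\lambda-a_k)\psi_k-b_{k-1}\psi_{k-1}.
\]
The vector $(\psi_k,b_{k-1}\psi_{k-1})$ is independent of $a_k$. It is obtained by applying to $(1,0)$ the i.i.d.\ matrices
\[
\begin{pmatrix}(\lambda-a_i)/b_i&-1/b_i\\ b_i&0\end{pmatrix}\in SL_2(\R),\qquad i<k.
\]
Their norms have a finite logarithmic moment, and they generate a noncompact, strongly irreducible group. By Furstenberg's theorem \cite{BL}, the norm of the vector tends to infinity almost surely. Since $a_k$ has a bounded density, $G_{[1,k]}(1,k)\to0$ in probability. By uniform integrability, $\mathsf m_\lambda(k)\to0$ for each $\lambda$, and $\mathsf m_\lambda(k)$ is continuous in $\lambda$. Moreover, $\mathsf m_\lambda(1)\to0$ as $|\lambda|\to\infty$. By compactness, there is $k_0$ such that every $\lambda$ admits some $k\le k_0$ with $C_0\mathsf m_\lambda(k)\le1/2$. Iterating \eqref{submult} concludes the proof.\qed

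\end{document}
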